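\documentclass[reqno,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem*{main:tits}{Theorem~\ref{thrm:tits}}
\newtheorem*{main:free}{Theorem~\ref{thrm:free}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\adv}[3]{\langle #1\mid #2,#3\rangle}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}

\begin{document}

\title{The Tits alternative for coarse median groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coarse medians, introduced by Bowditch, provide a common framework for hyperbolic groups, cubulated groups and mapping class groups. We prove that if a finitely generated group has a coarsely equivariant coarse median of finite rank, then each of its finitely generated subgroups is virtually abelian or contains a non-abelian free group. The free subgroups come from a result about actions that need not be proper: if a symmetric random walk on a group of coarsely median preserving isometries of a finite rank coarse median space escapes at linear speed, then the group contains a non-abelian free group.
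\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

A group satisfies the \emph{Tits alternative} if each of its finitely generated subgroups is virtually solvable or contains a non-abelian free group. Tits proved this for linear groups in \cite{tits72}. A \emph{coarse median} on a geodesic space is a coarsely Lipschitz ternary operation that, on each finite subset, resembles the median of a $\CAT(0)$ cube complex, up to an error depending on the size of the subset. It has \emph{finite rank} if the dimensions of these cube complexes are bounded. This notion is due to Bowditch \cite{bowditch13}. Hyperbolic groups, cocompactly cubulated groups, mapping class groups and hierarchically hyperbolic groups all have coarse medians of finite rank that are coarsely equivariant under left multiplication \cite{bowditch13,behrstock19}.

Several features shared by these examples are known to follow from the coarse median alone. These include a quadratic isoperimetric inequality \cite{bowditch13}, rapid decay \cite{bowditch14} and property A \cite{spakula17}. The Tits alternative, on the other hand, has been proved class by class. It is due to Ivanov and McCarthy for mapping class groups \cite{ivanov84,mccarthy85}, to Sageev--Wise for cubulated groups \cite{sageev05} (see also \cite{caprace11}), and to Durham--Hagen--Sisto for hierarchically hyperbolic groups \cite{durham17}. The result closest to ours is Fioravanti's alternative for groups acting on genuine median spaces of finite rank \cite{fioravanti18}. These proofs use globally defined walls or hyperbolic spaces, which the definition of a coarse median does not supply, and as far as we know the problem has remained open for coarse median groups.

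\medskip

We prove the following (see Section~\ref{sec:background} for the definitions).

\begin{main:tits}
Let $G$ be a finitely generated group with a coarsely equivariant coarse median of finite rank. Then every finitely generated subgroup of $G$ is virtually abelian or contains a non-abelian free group.
\end{main:tits}

In particular every non-amenable subgroup of $G$ contains a non-abelian free group, and every torsion subgroup of $G$ is locally finite (Corollary~\ref{cor:torsion}). Equivariance is often included in the definition of a coarse median group, but it is not part of the original definition in \cite{bowditch13}. Our proof needs it, and we do not settle the non-equivariant version of the problem.

The free subgroups are produced by the next theorem, in which the action is not assumed to be proper or cobounded.

\begin{main:free}
Let a group $G$ act by isometries on a geodesic space, coarsely preserving a coarse median of finite rank. If some finitely supported symmetric random walk on $G$ escapes at linear speed, then $G$ contains a non-abelian free group.
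\end{main:free}

The difficulty is that freeness concerns words of every length, while a coarse median controls only a bounded number of points at a time. For instance, a free group acting on an asymptotic cone yields only pairs of elements of $G$ with no short relation. Nor is it enough to find paths that are locally geodesic, since the boundary of a large square in the $\ell^1$-plane is such a path. We instead use a local condition, which we call steadiness, that rules out corners like those of the square. It has the property that a locally steady path cannot close up. Finite rank limits the number of scales at which a nearly geodesic path can fail to be steady, so a random walk is steady with high probability at some scale. We then label the edges of a graph of large girth by independent random elements.

The use of random walks to find free subgroups goes back to Guivarc'h \cite{guivarch90}; see also \cite{aoun11}. Our passage from local to global is in the spirit of the avalanche principle of Goldstein and Schlag \cite{goldstein01}, and one step in the choice of scale is the pigeonhole argument of coarse differentiation, as in \cite{eskin12}.

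Section~\ref{sec:background} contains the definitions and the results we quote. In Section~\ref{sec:weights} we express distances in asymptotic cones in terms of weighted walls. Steadiness is introduced in Section~\ref{sec:steady}, where we prove Theorem~\ref{thrm:free}. Section~\ref{sec:cyclic} limits the distortion of cyclic subgroups, and in Section~\ref{sec:tits} we deduce the Tits alternative.

\section{Background}\label{sec:background}

Here we review median algebras, coarse medians, asymptotic cones and amenability.

\subsection{Median algebras}

A \emph{median algebra} is a set $M$ with a symmetric operation $\mu\colon M^3\to M$ satisfying
\[
\mu(a,a,b)=a \quad\text{and}\quad \mu(a,b,\mu(c,d,e))=\mu(\mu(a,b,c),\mu(a,b,d),e)\text{.}
\]
A \emph{halfspace} is a non-empty proper subset $\hs\subset M$ such that $\mu(a,b,c)\in\hs$ exactly when at least two of $a,b,c$ lie in $\hs$. A \emph{wall} is a pair $\{\hs,M\setminus\hs\}$ with $\hs$ a halfspace. Two walls \emph{cross} if each side of one meets each side of the other, and we use the same word for their halfspaces. The \emph{rank} of $M$ is the supremum of the sizes of families of pairwise crossing walls.

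The \emph{crossing number} of a wall with a sequence $a_0,\dots,a_r$ is the number of indices $i$ such that the wall separates $a_{i-1}$ from $a_i$. The sequence is \emph{monotone} if all its crossing numbers are at most $1$. Two points of a finite median algebra are \emph{adjacent} if exactly one wall separates them.

\begin{cit}\cite[Sections~4--6]{bowditch13}\label{cit:median}
Let $M$ be a median algebra of rank at most $\nu$. Any two distinct points of $M$ are separated by a wall. Every finite subset of $M$ generates a finite subalgebra $\Pi$, which has rank at most $\nu$. This $\Pi$ is the vertex set of a $\CAT(0)$ cube complex whose hyperplanes correspond to the walls of $\Pi$. In particular any two points of $\Pi$ are joined by a monotone sequence in which consecutive terms are adjacent.
\end{cit}

Each wall of $\Pi$ is the restriction of a wall of $M$. Indeed, it separates some pair of adjacent points of $\Pi$, and any wall of $M$ separating this pair restricts to it.

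\subsection{Coarse medians}

\begin{definition}[Coarse median]\cite{bowditch13}
Let $(X,d)$ be a geodesic metric space. A map $\mu\colon X^3\to X$ is a \emph{coarse median of rank at most $\nu$} if there are $k\ge1$ and $h\colon\N\cup\{0\}\to[0,\infty)$ with the following properties.
\begin{enumerate}[label=(C\arabic*)]
\item For all $a,b,c,a',b',c'\in X$,
\[
d(\mu(a,b,c),\mu(a',b',c'))\le k\big(d(a,a')+d(b,b')+d(c,c')\big)+h(0)\text{.}
\]
\item For each $A\subseteq X$ with $1\le|A|\le p$ there are a finite median algebra $(\Pi,\mu_\Pi)$ of rank at most $\nu$ and maps $\pi\colon A\to\Pi$ and $\lambda\colon\Pi\to X$ such that
\[
d(a,\lambda\pi a)\le h(p) \quad\text{and}\quad d(\lambda\mu_\Pi(u,v,w),\mu(\lambda u,\lambda v,\lambda w))\le h(p)
\]
for all $a\in A$ and $u,v,w\in\Pi$.
\end{enumerate}
\end{definition}

\begin{definition}[Coarsely equivariant]
An isometric action of a group $G$ on $X$ \emph{coarsely preserves} $\mu$ if there is $\kappa$ such that $d(g\mu(a,b,c),\mu(ga,gb,gc))\le\kappa$ for all $g\in G$ and $a,b,c\in X$. A \emph{coarsely equivariant coarse median} on a finitely generated group is a coarse median on a locally finite Cayley graph that is coarsely preserved by the group.
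\end{definition}

Until the end of Section~\ref{sec:cyclic} we fix $X$, $\mu$, $k$, $h$ and $\nu\ge1$ as above, together with a point $o\in X$ and an isometric action of a group $G$ that coarsely preserves $\mu$. We write $|g|=d(o,go)$, and
\[
\adv{x}{p}{q}=d(p,\mu(p,q,x))\text{.}
\]
This measures how far from $p$ the point $x$ lands when it is projected to the interval between $p$ and $q$. By (C1) and (C2), the numbers $\adv{p}{p}{q}$ are bounded independently of $p$ and $q$.

The following lemma will let us bring a distant point into view of an asymptotic cone.

\begin{lemma}\label{lem:gate}
For each $p\in\N$ there is $C_p$ with the following property. Given $A\subseteq X$ with $1\le|A|\le p$ and $x\in X$, there is $x'\in X$ such that $d(x',A)\le C_p(\diam A+1)$ and $d(\mu(a,b,x),\mu(a,b,x'))\le C_p$ for all $a,b\in A$.
\end{lemma}

\begin{proof}
Write $A=\{a_1,\dots,a_r\}$ and apply (C2) to $A\cup\{x\}$. Put $u_1=\pi a_1$ and $u_i=\mu_\Pi(u_{i-1},\pi a_i,\pi x)$ for $2\le i\le r$, and let $x'=\lambda u_r$. A halfspace containing $\pi x$ and some $\pi a_i$ contains $u_i,\dots,u_r$. Hence for $a,b\in A$, no wall separating $\pi a$ from $\pi b$ separates $\pi x$ from $u_r$. It follows that $\mu_\Pi(\pi a,\pi b,\pi x)=\mu_\Pi(\pi a,\pi b,u_r)$, and now (C1) and (C2) give the second inequality. Since $\pi a_i=\mu_\Pi(\pi a_i,\pi a_i,\pi x)$, they also give
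\[
d(\lambda u_i,\lambda\pi a_i)\le k\,d(\lambda u_{i-1},\lambda\pi a_i)+h(0)+2h(p+1)\text{,}
\]
and the first inequality follows by induction on $i$.
\end{proof}

\subsection{Asymptotic cones}

Fix a non-principal ultrafilter on $\N$. Given points $o_n\in X$ and numbers $R_n\to\infty$, the ultralimit $Y$ of the pointed spaces $(X,d/R_n,o_n)$ is an \emph{asymptotic cone} of $X$. It is a geodesic space. By (C1) the coarse median induces a ternary operation on $Y$ that is $k$-Lipschitz in each variable. We keep the notation $d$, $\mu$ and $\adv{x}{p}{q}$ in $Y$.

\begin{cit}\cite[Theorem~2.3]{bowditch13}\label{cit:cone}
Every asymptotic cone of $X$, with the induced operation, is a median algebra of rank at most $\nu$.
\end{cit}

If $g_n\in G$ and the numbers $d(o_n,g_no_n)/R_n$ are bounded, then the sequence $(g_n)$ induces an isometry of $Y$. Since $\kappa/R_n\to0$, this isometry is also an automorphism of the median algebra.

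\subsection{Random walks and amenability}

A \emph{finitely supported symmetric random walk} on $G$ is a sequence $w_n=s_1\cdots s_n$, where the $s_i$ are independent and have a common finitely supported law that is invariant under inversion. We say that it \emph{escapes at linear speed} if there is $c>0$ such that $\Prob(|w_n|\ge cn)\to1$.

\begin{cit}\cite{kesten59}\label{cit:kesten}
Let $H$ be a non-amenable group with a finite symmetric generating set, and let $(w_n)$ be the corresponding simple random walk. Then there is $\rho<1$ such that $\Prob(w_n=g)\le\rho^n$ for all $g\in H$ and all $n$.
\end{cit}

For amenable subgroups our starting point is Bowditch's theorem on rapid decay.

\begin{cit}\cite{bowditch14}\label{cit:rd}
Let $\Gamma$ be a finitely generated group whose Cayley graph has a coarse median of finite rank, and let $B(r)$ be the ball of radius $r$ about the identity in $\Gamma$. There are $C,s>0$ such that $\|\phi*\psi\|_2\le Cr^s\|\phi\|_2\|\psi\|_2$ whenever $r\ge1$, the function $\phi$ is supported in $B(r)$, and $\psi\in\ell^2(\Gamma)$.
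\end{cit}

The following consequence of rapid decay was observed by Jolissaint \cite{jolissaint90}.

\begin{corollary}\label{cor:poly}
In the situation of Citation~\ref{cit:rd}, every amenable subgroup $H\le\Gamma$ satisfies $|H\cap B(r)|\le C^2r^{2s}$ for all $r\ge1$.
\end{corollary}

\begin{proof}
Let $\phi$ be the indicator function of $H\cap B(r)$. Letting $\psi$ run through the indicator functions of a F{\o}lner sequence in $H$, we get $\|\phi\|_1\le Cr^s\|\phi\|_2$.
\end{proof}

\section{Weighted walls}\label{sec:weights}

Let $Y$ be an asymptotic cone of $X$. In this section we show that on a finite subalgebra of $Y$, distance is comparable to a weighted count of walls. It is essential for us that the constant does not depend on the subalgebra or on the cone. This fact is due to Bowditch \cite{bowditch14} (see also \cite{zeidler16}), and we include a short proof.

\begin{lemma}\label{lem:monotone}
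If $a=a_0,a_1,\dots,a_r=b$ is a monotone sequence in $Y$, then
\[
\sum_{i=1}^r d(a_{i-1},a_i)\le k^2\nu\,d(a,b)\text{.}
\]
\end{lemma}

\begin{proof}
Let $a=c_0,\dots,c_n=b$ divide a geodesic into $n$ equal parts. Put $x_0=a$ and $x_t=\mu(x_{t-1},c_t,b)$ for $1\le t\le n$. Then $x_n=b$. A halfspace containing $b$ and $x_{t-1}$ contains $x_t$, so $x_0,\dots,x_n$ is monotone. Since $x_{t-1}=\mu(x_{t-1},c_{t-1},b)$, we have $d(x_{t-1},x_t)\le k\,d(a,b)/n$.

Work in the finite subalgebra generated by the $a_i$ and the $x_t$, and order the halfspaces that contain $b$ but not $a$ by inclusion. Two incomparable ones cross, so by Dilworth's theorem they can be divided into at most $\nu$ chains. To such a halfspace $\hs$ assign the pair $(i,t)$ of least indices with $a_i\in\hs$ and $x_t\in\hs$. Both indices are non-decreasing along a descending chain. Hence at most $\nu(r+n)$ pairs are assigned in total.

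Let $\phi_i(x)=\mu(a_{i-1},a_i,x)$. This map is $k$-Lipschitz, and it sends $a$ to $a_{i-1}$ and $b$ to $a_i$. A wall separating $\phi_i(x_{t-1})$ from $\phi_i(x_t)$ separates $a_{i-1}$ from $a_i$ and also $x_{t-1}$ from $x_t$. Thus $\phi_i(x_{t-1})=\phi_i(x_t)$ unless $(i,t)$ is an assigned pair, and
\[
\sum_i d(a_{i-1},a_i)\le\sum_{i,t}d(\phi_i(x_{t-1}),\phi_i(x_t))\le\nu(r+n)\frac{k^2d(a,b)}{n}\text{.}
\]
Now let $n\to\infty$.
\end{proof}

From now on we put $L=k^3\nu$. Suppose the walls of a finite median algebra have been given non-negative weights. For subsets $A$ and $B$ we write $w(A\mid B)$ for the total weight of the walls that have $A$ on one side and $B$ on the other, omitting braces.

\begin{lemma}\label{lem:weights}
The walls of any finite subalgebra $\Pi\subseteq Y$ can be given non-negative weights so that for all $p,q,x\in\Pi$,
\begin{gather}
d(p,q)\le w(p\mid q)\le L\,d(p,q)\text{,}\label{eq:dist}\\
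\adv{x}{p}{q}\le w(p\mid q,x)\le L\adv{x}{p}{q}\text{.}\label{eq:adv}
\end{gather}
\end{lemma}

\begin{proof}
Let the weight of a wall be the largest distance between two adjacent points of $\Pi$ that it separates. Suppose $(u,v)$ and $(u',v')$ are two such pairs for the same wall, with $u$ and $u'$ on the same side. Then $u'=\mu(u',v',u)$ and $v'=\mu(u',v',v)$, so $d(u',v')\le k\,d(u,v)$. The weight therefore lies between $d(u,v)$ and $k\,d(u,v)$.

Join $p$ to $q$ by a monotone sequence $a_0,\dots,a_r$ in $\Pi$ whose consecutive terms are adjacent. It is also monotone in $Y$. We get
\[
d(p,q)\le\sum_i d(a_{i-1},a_i)\le w(p\mid q)\le k\sum_i d(a_{i-1},a_i)\text{,}
\]
and Lemma~\ref{lem:monotone} gives \eqref{eq:dist}. A wall separates $p$ from $\mu(p,q,x)$ exactly when it separates $p$ from both $q$ and $x$, so \eqref{eq:adv} is a special case of \eqref{eq:dist}.
\end{proof}

\section{Steady tuples and free subgroups}\label{sec:steady}

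We now introduce the local condition that prevents a path from closing up, show that it holds most of the time along bi-Lipschitz sequences, and use it to construct free subgroups. Fix an integer
\[
m>2(\nu+1)L\text{.}
\]

\subsection{From local to global}

\begin{definition}[Steady]
Let $D>0$. An $(m+2)$-tuple of points of $X$ is \emph{$D$-steady} if each of its $G$-translates $(p_0,\dots,p_{m+1})$ satisfies the following.
\begin{enumerate}[label=(S\arabic*)]
\item We have $\adv{p_0}{p_0}{p_1}\le D$, and $\adv{p_j}{p_0}{p_1}>D$ for all $1\le j\le m+1$.
\item For every $x\in X$ with $\adv{x}{p_0}{p_1}\le D$, there is $1\le j\le m$ with $\adv{x}{p_j}{p_{j+1}}\le D$.
\end{enumerate}
\end{definition}

One should read $\adv{x}{p}{q}\le D$ as saying that $x$ lies behind the step from $p$ to $q$. Then (S2) says that a point behind the first step is also behind one of the next $m$ steps. The same constant $D$ appears in its hypothesis and in its conclusion, so it can be iterated without loss. By definition, steadiness is invariant under $G$.

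\begin{lemma}\label{lem:global}
Let $p_0,p_1,\dots$ be a sequence in $X$ such that $(p_i,\dots,p_{i+m+1})$ is $D$-steady for all $i\ge0$. Then $p_n\ne p_0$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Let $i<n$ be the largest index with $\adv{p_0}{p_i}{p_{i+1}}\le D$. It exists because (S1) shows that the index $0$ qualifies. By (S2) the same inequality holds for some index $i+j$ with $1\le j\le m$. Then $i+j\ge n$, so $1\le n-i\le m$. Now (S1) gives $\adv{p_n}{p_i}{p_{i+1}}>D$, and hence $p_n\ne p_0$.
\end{proof}

\subsection{Finding steady tuples}

We need some notation for sampling a sequence at many scales. Given $J,K\in\N$, put $P=(m+1)^J$ and $M=P^K$, and consider a sequence $y_0,\dots,y_M$. For $0\le l<K$ and $0\le a<M/P^{l+1}$, the $a$th \emph{block of level $l$} is the subsequence
\[
z_i=y_{aP^{l+1}+iP^l}\qquad(0\le i\le P)\text{.}
\]
For $0\le t<J$, the $t$th \emph{window} of this block is the tuple
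\[
\tau(l,a,t)=\big(z_{j(m+1)^t}\big)_{0\le j\le m+1}\text{.}
\]
All the windows of a block begin at $z_0$, and the last point of each window is the second point of the next. By a \emph{random triple} $(l,a,t)$ we mean one obtained by choosing $l$ uniformly, and then choosing $a$ and $t$ uniformly and independently.

\begin{proposition}\label{prop:most}
For all $\Lambda\ge1$ and $\varepsilon>0$ there are $J,K\in\N$ and $R_0>0$ with the following property. Suppose $R\ge R_0$, and $y_0,\dots,y_M\in X$ satisfy
\begin{equation}\label{eq:bilip}
R|i-j|\le d(y_i,y_j)\le\Lambda R|i-j|\quad\text{for all } i,j\text{.}
\end{equation}
Then for a random triple $(l,a,t)$, the probability that $\tau(l,a,t)$ fails to be $\frac{RP^l}{L+1}$-steady is at most $\varepsilon$.
\end{proposition}

\begin{proof}
Choose $J>2\nu/\varepsilon$, which determines $P$, and then choose $K>2(L+1)L\Lambda P/\varepsilon$. Call a triple \emph{bad} if its window fails to be steady with the stated constant. If no $R_0$ works, then there is a sequence of counterexamples, with parameters $R_n\to\infty$. After passing to a subsequence, the set of bad triples does not depend on $n$. We will show that this set has probability less than $\varepsilon$, which is a contradiction.

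\textbf{Step 1: Passing to a cone.} The first inequality of (S1) holds once $R_n$ is large. After passing to a further subsequence, each bad triple is bad for the same reason for all $n$: either the second inequality of (S1) fails for a fixed $j$, or (S2) fails. A failure for a translate of a window gives the corresponding inequalities for the window itself, up to an additive error of $\kappa$. When (S2) fails, Lemma~\ref{lem:gate} lets us take the point $x$ within distance $O(R_n)$ of the window, at the cost of a further additive error of $C_{m+2}$.

Let $Y$ be the asymptotic cone based at the initial points of the counterexamples, with scaling factors $R_n$. The additive errors disappear in $Y$. We obtain points $y_0,\dots,y_M\in Y$ satisfying \eqref{eq:bilip} with $R=1$. Put $D_l=P^l/(L+1)$. For each bad triple $(l,a,t)$, the window $(p_0,\dots,p_{m+1})$ in $Y$ has one of the following two properties.
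\begin{enumerate}[label=(B\arabic*)]
\item There is $1\le j\le m+1$ with $\adv{p_j}{p_0}{p_1}\le D_l$.
\item There is $x\in Y$ with $\adv{x}{p_0}{p_1}\le D_l$ and $\adv{x}{p_j}{p_{j+1}}\ge D_l$ for all $1\le j\le m$.
\end{enumerate}
Choose one such $x$ for each bad triple satisfying (B2). Let $\Pi$ be the finite subalgebra generated by these points and the $y_i$, and weight its walls as in Lemma~\ref{lem:weights}. For the rest of the proof, walls and halfspaces are those of $\Pi$.

\textbf{Step 2: Most blocks are straight.} Define the \emph{defect} of a block $z_0,\dots,z_P$ to be the non-negative number
\[
\sum_{i=1}^P w(z_{i-1}\mid z_i)-w(z_0\mid z_P)\text{.}
\]
Call a block of level $l$ \emph{straight} if its defect is at most $D_l$. For $0\le l\le K$ let
\[
\Sigma_l=\sum_{i=1}^{M/P^l}w(y_{(i-1)P^l}\mid y_{iP^l})\text{.}
\]
The defects of the $M/P^{l+1}$ blocks of level $l$ add up to $\Sigma_l-\Sigma_{l+1}$. Hence the proportion of them that are not straight is at most $(L+1)P(\Sigma_l-\Sigma_{l+1})/M$. By \eqref{eq:dist} we have $\Sigma_0\le L\Lambda M$. Averaging over $l$, we find that the block of a random triple fails to be straight with probability at most $(L+1)PL\Lambda/K<\varepsilon/2$.

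\textbf{Step 3: A straight block has at most $\nu$ bad windows.} Fix a straight block $z_0,\dots,z_P$ of level $l$, and write $D=D_l$. Call a wall, or either of its halfspaces, \emph{simple} if its crossing number with this block is at most $1$. A wall that is not simple contributes at least twice its weight to the defect. So the walls that are not simple have total weight at most $D/2$.

Let $(p_0,\dots,p_{m+1})$ be a bad window of this block. A simple wall separating $p_0$ from $p_1$ separates $p_0$ from every $p_j$ with $j\ge1$. Thus
\[
w(p_0\mid p_1,p_j)\ge d(p_0,p_1)-D/2\ge(L+1)D-D/2>LD\text{,}
\]
and \eqref{eq:adv} excludes (B1). Therefore (B2) holds, and by \eqref{eq:adv} the chosen point $x$ satisfies
\begin{equation}\label{eq:early}
w(p_0\mid p_1,x)\le LD\text{.}
\end{equation}
For each $1\le j\le m$ we also have $w(p_j\mid p_{j+1},x)\ge D$, and simple walls account for at least $D/2$ of this weight. The simple walls arising for different values of $j$ are distinct, and each of them separates $p_0$ from both $p_{m+1}$ and $x$. We conclude that
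\begin{equation}\label{eq:late}
\text{the simple walls counted in } w(p_0\mid p_{m+1},x) \text{ have total weight at least } mD/2\text{.}
\end{equation}

Now suppose the windows with indices $t_0<\dots<t_\nu$ are all bad. Let $u_i$ be the second point of the window with index $t_i$, let $v_i$ be its last point, and let $x_i$ be its chosen point. Then $z_0,u_0,v_0,u_1,v_1,\dots,u_\nu,v_\nu$ occur in this order along the block, where possibly $v_i=u_{i+1}$.

Discard every halfspace that omits $z_0$ and contains both $u_j$ and $x_j$ for some $j$. By \eqref{eq:early} the corresponding walls have total weight at most $(\nu+1)LD$, which is less than $mD/2$. By \eqref{eq:late}, for each $i$ there is therefore a simple halfspace $\hs_i$ that has not been discarded, omits $z_0$, and contains $v_i$ and $x_i$.

Let $i<j$. Since $\hs_i$ is simple, it contains all points of the block from $v_i$ onward, and in particular it contains $u_j$ and $v_j$. As $\hs_i$ was not discarded, $x_j\notin\hs_i$. As $\hs_j$ contains $x_j$ and was not discarded, $u_j\notin\hs_j$. In summary,
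\[
z_0\notin\hs_i\cup\hs_j\text{,}\qquad u_j\in\hs_i\setminus\hs_j\text{,}\qquad x_j\in\hs_j\setminus\hs_i\text{,}\qquad v_j\in\hs_i\cap\hs_j\text{.}
\]
So $\hs_0,\dots,\hs_\nu$ cross pairwise. This is impossible, since $\Pi$ has rank at most $\nu$ by Citations~\ref{cit:median} and~\ref{cit:cone}.

By Steps 2 and 3, a random triple is bad with probability less than $\varepsilon/2+\nu/J<\varepsilon$.
\end{proof}

\subsection{Random walks}

For a random walk, all the windows of a given scale have the same law up to translation. This turns Proposition~\ref{prop:most} into a statement about a single window.

\begin{corollary}\label{cor:walk}
Let $(w_n)$ be a finitely supported symmetric random walk on $G$ that escapes at linear speed. For each $\varepsilon>0$ there are $n\in\N$ and $D>0$ such that $(o,w_no,w_{2n}o,\dots,w_{(m+1)n}o)$ is $D$-steady with probability at least $1-2\varepsilon$.
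\end{corollary}

\begin{proof}
Choose $c>0$ with $\Prob(|w_n|\ge cn)\to1$, and choose $\Lambda\ge1$ such that every possible step $s$ of the walk has $|s|\le\Lambda c$. Let $J$, $K$ and $R_0$ be as in Proposition~\ref{prop:most}. For $N\in\N$ put $R=cN$, and put $y_i=w_{iN}o$ for $0\le i\le M$. The upper bound in \eqref{eq:bilip} always holds. For each of the finitely many pairs $i<j$, the distance $d(y_i,y_j)$ has the law of $|w_{(j-i)N}|$. Hence we can fix $N$ so large that $R\ge R_0$ and \eqref{eq:bilip} holds with probability at least $1-\varepsilon$.

Choose a random triple independently of the walk. Its window fails to be $\frac{RP^l}{L+1}$-steady with probability at most $2\varepsilon$, so the same bound holds for some particular triple $(l,a,t)$. After translation by $w_{aP^{l+1}N}^{-1}$, the window of this triple has the law of the tuple in the statement, with $n=(m+1)^tP^lN$. Since steadiness is invariant under $G$, we are done.
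\end{proof}

\begin{theorem}\label{thrm:free}
Let a group $G$ act by isometries on a geodesic space, coarsely preserving a coarse median of finite rank. If some finitely supported symmetric random walk on $G$ escapes at linear speed, then $G$ contains a non-abelian free group.
\end{theorem}

\begin{proof}
Let $\Theta$ be a finite connected $3$-regular graph of girth greater than $m+1$. Let $Q$ be the number of oriented non-backtracking paths with $m+1$ edges in $\Theta$. Apply Corollary~\ref{cor:walk} with $\varepsilon<1/(2Q)$ to obtain $n$ and $D$.

Orient the edges of $\Theta$ and label them by independent random elements $g(e)$ of $G$, each with the law of $w_n$. Give the reverse of $e$ the label $g(e)^{-1}$, which has the same law because the walk is symmetric. To an edge path $e_1,e_2,\dots$ we associate the sequence
\[
o,\quad g(e_1)o,\quad g(e_1)g(e_2)o,\quad\dots
\]
in $X$. By the assumption on the girth, a non-backtracking path with $m+1$ edges does not traverse any edge twice, in either direction. Its labels are therefore independent, and its associated tuple is $D$-steady with probability at least $1-2\varepsilon$. Since $2\varepsilon Q<1$, we can fix a labeling for which all $Q$ of these tuples are $D$-steady.

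The labeling defines a homomorphism $\phi\colon\pi_1(\Theta)\to G$. A non-trivial element $\gamma\in\pi_1(\Theta)$ is represented by a closed non-backtracking path with $r\ge1$ edges. Extend it to an infinite non-backtracking path, and let $p_0,p_1,\dots$ be the associated sequence. Any $m+2$ consecutive terms form a translate of one of the $Q$ tuples, so they form a $D$-steady tuple. By Lemma~\ref{lem:global} we have $\phi(\gamma)o=p_r\ne o$. Thus $\phi$ is injective, and $\pi_1(\Theta)$ is a non-abelian free group.
\end{proof}

\section{Distortion of cyclic subgroups}\label{sec:cyclic}

Theorem~\ref{thrm:free} and Corollary~\ref{cor:poly} will reduce the Tits alternative to the study of nilpotent subgroups. To show that these are virtually abelian we need a bound on distortion. We begin in a cone, with a quantitative relative of Fioravanti's theorem that isometries of connected finite rank median spaces are semisimple \cite{fioravanti24}. The proof compares a halfspace with its translates, as is standard for cube complexes \cite{caprace11}.

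\begin{lemma}\label{lem:cone_powers}
Let $Y$ be an asymptotic cone of $X$, let $y\in Y$, and let $g$ be an isometry of $Y$ that is also a median automorphism. If $n$ is a positive multiple of $\nu!$ and $j\in\N$, then
\[
L\,d(y,g^{jn}y)\ge j\big(d(y,g^ny)-2\nu L\,d(y,gy)\big)\text{.}
\]
\end{lemma}

\begin{proof}
Write $y_i=g^iy$. Let $\Pi$ be the subalgebra generated by $y_0,\dots,y_{jn+\nu}$, weighted as in Lemma~\ref{lem:weights}. Fix $1\le i\le j$, and put $a=(i-1)n$ and $b=in$. Consider a wall of $\Pi$ that separates $y_a$ from $y_b$. It comes from a halfspace $\hs$ of $Y$ with $y_a\notin\hs$ and $y_b\in\hs$. The halfspaces $\hs,g\hs,\dots,g^\nu\hs$ do not all cross pairwise, so there is $1\le r\le\nu$ such that $\hs$ and $g^r\hs$ do not cross. Note that $r$ divides $n$. At least one of the following holds.
\begin{enumerate}
\item $\hs\cap g^r\hs=\emptyset$. Then $y_{b+r}\notin\hs$, so the wall separates two consecutive terms of $y_b,\dots,y_{b+\nu}$.
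\item $\hs\cup g^r\hs=Y$. Then $y_{a+r}\in\hs$, so the wall separates two consecutive terms of $y_a,\dots,y_{a+\nu}$.
\item $\hs\subseteq g^r\hs$. Then $y_b\in g^n\hs$, so $y_a\in\hs$. This case therefore does not occur.
\item $g^r\hs\subseteq\hs$. Then $g^n\hs\subseteq\hs$, so the wall separates $\{y_0,y_n,\dots,y_a\}$ from $\{y_b,y_{b+n},\dots,y_{jn}\}$.
\end{enumerate}
By \eqref{eq:dist}, the walls in the first two cases have total weight at most $2\nu L\,d(y,gy)$. So the walls in the last case have total weight at least $d(y,g^ny)-2\nu L\,d(y,gy)$. The walls obtained in this way for different values of $i$ are distinct, and all of them separate $y_0$ from $y_{jn}$. Another application of \eqref{eq:dist} gives the result.
\end{proof}

\begin{lemma}\label{lem:powers}
Let $n\ge0$ be a multiple of $\nu!$ and let $j\in\N$. There is $R_0$ such that for all $g\in G$ and all $R\ge\max\{R_0,|g|\}$,
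\[
L|g^{jn}|\ge j\big(|g^n|-(2\nu L+1)R\big)\text{.}
\]
\end{lemma}

\begin{proof}
This is trivial for $n=0$. If it fails for some $n>0$, then there are counterexamples $(g_i,R_i)$ with $R_i\to\infty$. Let $Y$ be the cone based at $o$ with scaling factors $R_i$, and let $y$ be its base point. The $g_i$ induce an isometric median automorphism $g$ of $Y$ with $d(y,gy)\le1$ and
\[
L\,d(y,g^{jn}y)\le j\big(d(y,g^ny)-2\nu L-1\big)\text{.}
\]
This contradicts Lemma~\ref{lem:cone_powers}.
\end{proof}

\begin{proposition}\label{prop:distortion}
Let $c\in G$ and put $f(N)=\max_{0\le i\le N}|c^i|$. Suppose there is $\alpha>0$ such that $f(N)\ge N^\alpha$ for all large $N$. Then there is no $\beta<1$ with $f(N)=O(N^\beta)$.
\end{proposition}

\begin{proof}
Let $\beta<1$, and put $C=2\nu L+1+\nu!$. Choose an integer $M$ so large that
\[
M^\alpha>2C\quad\text{and}\quad\frac{M}{2L}>\max\{2C,M^\beta\}\text{.}
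\]
Given $N$, choose $0\le i\le MN$ with $|c^i|=f(MN)$. Write $i=nN+i'$, where $0\le n\le M$ is a multiple of $\nu!$ and $0\le i'<\nu!\,N$. Then $|c^{i'}|\le\nu!\,f(N)$, so $|c^{nN}|\ge f(MN)-\nu!\,f(N)$. There are only finitely many possibilities for $n$. Hence for all large $N$ we may apply Lemma~\ref{lem:powers} with $g=c^N$, $j=M$ and $R=f(N)$, and we obtain
\begin{equation}\label{eq:recursion}
Lf(M^2N)\ge M\big(f(MN)-Cf(N)\big)\text{.}
\end{equation}

Put $a_t=f(M^t)$. Since $a_t\ge M^{\alpha t}$ for large $t$ and $M^\alpha>2C$, there are arbitrarily large $t$ with $a_{t+1}\ge2Ca_t$. For any large such $t$, the inequality \eqref{eq:recursion} gives
\[
a_{t+2}\ge\frac{M}{2L}\,a_{t+1}\ge2Ca_{t+1}\text{.}
\]
By induction, $a_{t+1}\ge\frac{M}{2L}a_t$ for all large $t$. As $\frac{M}{2L}>M^\beta$, the ratios $f(M^t)/M^{\beta t}$ are unbounded.
\end{proof}

\section{The Tits alternative}\label{sec:tits}

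It remains to apply the results above to the action of a group on its Cayley graph.

\begin{theorem}\label{thrm:tits}
Let $G$ be a finitely generated group with a coarsely equivariant coarse median of finite rank. Then every finitely generated subgroup of $G$ is virtually abelian or contains a non-abelian free group.
\end{theorem}

\begin{proof}
Let $X$ be the Cayley graph carrying the coarse median, and let $o$ be the identity, so that $|g|$ is word length in $G$. Let $H\le G$ be finitely generated.

\textbf{Case 1:} Suppose $H$ is not amenable. Let $(w_n)$ and $\rho<1$ be as in Citation~\ref{cit:kesten}. There is $b>1$ such that the ball of radius $r$ in $G$ has at most $b^r$ elements for all $r\ge0$. Choose $\delta>0$ with $b^\delta\rho<1$. Then
\[
\Prob(|w_n|\le\delta n)\le(b^\delta\rho)^n\to0\text{,}
\]
so the walk escapes at linear speed. Theorem~\ref{thrm:free}, applied to the action of $H$ on $X$, shows that $H$ contains a non-abelian free group.

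\textbf{Case 2:} Suppose $H$ is amenable. A ball about the identity in a word metric on $H$ lies in a ball of proportional radius in $G$, so $H$ has polynomial growth by Corollary~\ref{cor:poly}. By Gromov's theorem \cite{gromov81} it is virtually nilpotent, and hence has a torsion-free nilpotent subgroup $H_0$ of finite index. We claim that $H_0$ is abelian.

If not, choose an element $a$ of the second center of $H_0$ that is not central, and choose $b\in H_0$ with $c=[a,b]\ne1$. Then $c$ is central in $H_0$ and has infinite order, and $c^{uv}=[a^u,b^v]$ for all integers $u$ and $v$. Every $0\le i\le N$ can be written as $u\lceil\sqrt N\rceil+v$ with $0\le u,v\le\lceil\sqrt N\rceil$. So the function $f$ of Proposition~\ref{prop:distortion} satisfies $f(N)=O(\sqrt N)$. On the other hand, the $N+1$ distinct elements $c^0,\dots,c^N$ lie in $H\cap B(f(N))$, so Corollary~\ref{cor:poly} gives $N+1\le C^2f(N)^{2s}$. Thus $f(N)\ge N^{1/(3s)}$ for all large $N$. This contradicts Proposition~\ref{prop:distortion}.
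\end{proof}

We end with what this says about subgroups that need not be finitely generated.

\begin{corollary}\label{cor:torsion}
Let $G$ be as in Theorem~\ref{thrm:tits}. A subgroup of $G$ is amenable if and only if it contains no non-abelian free group, and in that case it is locally virtually abelian. In particular every torsion subgroup of $G$ is locally finite.
\end{corollary}

\begin{proof}
An amenable group has no non-abelian free subgroup. Conversely, if $H\le G$ has no such subgroup, then Theorem~\ref{thrm:tits} shows that all finitely generated subgroups of $H$ are virtually abelian. Thus $H$ is a directed union of amenable groups, and so is amenable. The last assertion holds because a finitely generated virtually abelian torsion group is finite.
\end{proof}

\end{document}
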